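\documentclass[12pt,reqno,a4paper]{amsproc}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{corol}[theo]{Corollary}

\newcommand{\dbF}{\mathbb F}
\newcommand{\dbZ}{\mathbb Z}
\newcommand{\dbC}{\mathbb C}
\newcommand{\dbA}{\mathbb A}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\mcal}{\mathcal}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{Bounds on operator norms over finite fields -- a non-abelian Weil bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected algebraic group over $\dbF_q$, and let $Z\subseteq G$ be a geometrically irreducible curve which lies in no coset of a proper subgroup. We prove that, for every irreducible representation $\rho$ of $G(\dbF_q)$ of dimension greater than one, the sum of $\rho$ over $Z(\dbF_q)$ has operator norm $O(\sqrt q)$. We also prove square-root cancellation for generic subvarieties of any dimension, and a uniform bound for spherical functions on arbitrary homogeneous spaces. These results follow from a general theorem: the norm of an operator whose kernel is a trace function has the order of a half-integral power of $q$, with an upper bound that depends only on this power and on the complexity of the kernel.
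\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be an algebraic group over $k=\dbF_q$, let $H$ be a subgroup, and let $\rho$ be an irreducible representation of $G(k)$. The multiplicity of $\rho$ in $\dbC[G(k)/H(k)]$ is the trace of the average of $\rho$ over $H(k)$. For $G$ reductive and $G/H$ spherical, this trace is bounded independently of $q$ and $\rho$, by work of Aizenbud and Avni \cite{AA} in type $A$ and of Shechter \cite{Sh} in general. The finer harmonic analysis of $G(k)$ and its homogeneous spaces concerns spherical functions, Hecke operators and Cayley graphs. It is governed by averages of $\rho$ over subvarieties which are not subgroups, and by their norms rather than their traces. Our first result bounds these norms.

\begin{mainthm}\label{thm:weil}
Let $G$ be a connected algebraic group over $k$, let $Z$ be a geometrically irreducible variety, and let $\varphi$ be a bounded algebraic function on $Z$. Let $\gamma:Z\to G$ be a morphism whose image is not contained, over $\bar k$, in a coset of a proper closed subgroup. Then every irreducible unitary representation $\rho$ of $G(k)$ with $\dim\rho>1$ satisfies
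\[\Big\|\sum_{z\in Z(k)}\varphi(z)\rho(\gamma(z))\Big\|\le C\,q^{\dim Z-1/2},\]
where $C$ depends only on the complexity of $G,Z,\gamma$ and $\varphi$.
\end{mainthm}

The terms \emph{complexity} and \emph{algebraic function} are defined in \S\ref{subsection:notation}. Bounded algebraic functions include the constant $1$, additive and multiplicative characters of polynomials, and trace functions of lisse sheaves pure of weight $0$. Varieties and morphisms defined over $\dbZ$ have bounded complexity, so for them $C$ does not depend on the finite field.

If $Z$ is a curve, the estimate has the shape of Weil's bound for character sums \cite{Weil}. For example, there is an absolute constant $C$ such that
\[\Big\|\sum_{t\in\dbF_q}\rho\begin{pmatrix}1+t^2&t\\ t&1\end{pmatrix}\Big\|\le C\sqrt q\]
for all $q\ge4$ and all non-trivial irreducible representations $\rho$ of $\mathrm{SL}_2(\dbF_q)$. More generally, in a simply connected semisimple group, any curve as in Theorem~\ref{thm:weil} defines Cayley graphs which meet the Ramanujan bound up to a constant factor. Parseval's identity shows that the order $\sqrt q$ cannot be improved.

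For homogeneous spaces we obtain the following, with no assumption of reductivity or sphericity.

\begin{mainthm}\label{thm:angle}
Let $H_1,H_2$ be connected subgroups of an algebraic group $G$ over $k$, and let $\rho$ be a unitary representation of $G(k)$. Let $e_i$ be the orthogonal projection onto the $H_i(k)$-fixed vectors, and $e_{12}$ the orthogonal projection onto the vectors fixed by both groups. Then
\[\norm{e_1e_2-e_{12}}\le Cq^{-1/2},\]
where $C$ depends only on the complexity of $G,H_1$ and $H_2$. If $H_1$ and $H_2$ generate $G$, and $\rho$ is irreducible of dimension greater than one, then $\norm{e_1e_2}\le Cq^{-1/2}$.
\end{mainthm}

In particular, suppose that $g\in G(k)$ and that $H$ and $gHg^{-1}$ generate $G$. Then every normalized spherical function on $G(k)/H(k)$, attached to an irreducible representation of dimension greater than one, is $O(q^{-1/2})$ at $g$. In the setting of \cite{Sh}, where the multiplicities are bounded, the same then holds for the relative characters.

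For generic subvarieties there is square-root cancellation in every dimension. Write $k_n=\dbF_{q^n}$, fix a non-trivial additive character $\psi$ of $k$, and put $\psi_n=\psi\circ\Tr_{k_n/k}$.

\begin{mainthm}\label{thm:deligne}
Let $Z\subseteq\dbA^N$ be a variety of dimension $e$, and let $\gamma:Z\to G$ be a morphism to an algebraic group. Let $\mcal P$ be the affine space of polynomials on $\dbA^N$ of degree at most $D$, where $D>2\dim G$.
\begin{enumerate}
\item There is a dense open subset $\mcal U\subseteq\mcal P$ such that, for all $n\ge1$, all $P\in\mcal U(k_n)$ and all unitary representations $\rho$ of $G(k_n)$,
\[\Big\|\sum_{z\in Z(k_n)}\psi_n(P(z))\rho(\gamma(z))\Big\|\le Cq^{ne/2}.\]
\item For $1\le r\le e$ there is a dense open subset $\mcal U\subseteq\mcal P^r$ such that, for all $n\ge1$, all $P\in\mcal U(k_n)$ and all unitary representations $\rho$ of $G(k_n)$,
\[\Big\|\sum_{z\in Z(k_n),\ P(z)=0}\rho(\gamma(z))-q^{-nr}\sum_{z\in Z(k_n)}\rho(\gamma(z))\Big\|\le Cq^{n(e-r)/2}.\]
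\end{enumerate}
The constant $C$ depends only on $D$ and on the complexity of $G,Z$ and $\gamma$.
\end{mainthm}

If $Z=G$ and $\rho$ is non-trivial and irreducible, the second sum in (2) vanishes. Thus a generic complete intersection of large degree in a linear algebraic group has square-root cancellation in all non-trivial irreducible representations simultaneously.

Estimates of this strength are classical when the operator can be diagonalized by character sums. This is so for commutative groups \cite{Weil,WeilI,KL,FFK}, for conjugacy classes in finite groups of Lie type \cite{Gluck}, and for particular Gelfand pairs such as the finite upper half plane \cite{Katz}. Gluck's bound on character ratios is the case $H=\Delta G\subseteq G\times G$ of Theorem~\ref{thm:angle}, except that his constant is independent of the rank. For a general subvariety of a non-commutative group, the Lang--Weil estimate applied to a high convolution power saves only a factor $q^{-\epsilon}$, with $\epsilon$ depending on $G$. We are not aware of a better general bound in the literature.

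All three theorems rest on the following statement, in which no group appears. An algebraic function $f$ on a product $X\times Y$ defines operators
\[T_n:\ell^2(Y(k_n))\to\ell^2(X(k_n)),\qquad (T_nv)(x)=\sum_{y\in Y(k_n)}f_n(x,y)v(y).\]

\begin{mainthm}\label{thm:norm}
Unless all the $T_n$ vanish, there is an integer $a$ such that
\[\norm{T_n}\le Cq^{na/2}\quad\text{for all }n\ge1,\qquad\text{and}\qquad\limsup_{n\to\infty}q^{-na/2}\norm{T_n}\ge1.\]
The constant $C$ depends only on the complexity of $X,Y$ and $f$.
\end{mainthm}

Consequently, any cancellation over large extensions of $k$, however slight, improves to a saving of $q^{1/2}$ over $k$ itself. As a further application we obtain the optimal exponent $1/2$ for the discrepancy in the algebraic regularity lemma, where Tao \cite{Tao} has $1/4$; see Proposition~\ref{propo:regularity}.

The proofs in \cite{AA,Sh} estimate a multiplicity over large extensions of $k$, and then return to $k$ by using that the multiplicity is controlled by powers of Frobenius eigenvalues. An operator norm is not of this form, but each moment $\Tr((T_nT_n^*)^m)$ is. By the quantitative sheaf theory of Sawin, Forey, Fres\'an and Kowalski \cite{SFFK}, the number of eigenvalues involved is at most exponential in $m$. We can therefore return to $k$ with every moment and take $m$-th roots, as in the tensor power trick of \cite{WeilI}. The exponent $a$ is an integer because the growth rates of the moments form a convex sequence of integers.

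The qualitative inputs to Theorem~\ref{thm:norm} use familiar ideas. These are a fourth moment computation as in \cite{FKM,Tao}, the high multiplicity of eigenvalues in the regular representation as in \cite{SX}, and the independence of the values of a random polynomial as in \cite{Bukh}, applied to random Cayley graphs as in \cite{AR}. Our constants are far from optimal, and we do not describe the open sets in Theorem~\ref{thm:deligne} explicitly.

\subsection{Notation and Organization}\label{subsection:notation}
Theorem~\ref{thm:norm} is proved in \S\ref{section:operators}, and Theorems~\ref{thm:weil}, \ref{thm:angle} and \ref{thm:deligne} in \S\ref{section:representations}. Appendix~\ref{appendix:regularity} treats the regularity lemma.

A variety is a reduced quasi-projective $k$-scheme with a given embedding in projective space. Products carry the Segre embedding. A variety has \emph{complexity at most $c$} if it is the difference of two closed subsets of $\mathbb P^N$, with $N\le c$, each cut out by at most $c$ forms of degree at most $c$. A morphism has complexity at most $c$ if its source, target and graph do. An algebraic group has complexity at most $c$ if its multiplication and inversion do. By elimination theory, bounded complexity is preserved under forming products, composites, fibres and closures of images.

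Fix a prime $\ell\nmid q$ and identify $\Ql$ with $\dbC$. Sheaves are constructible $\Ql$-sheaves, and \emph{pure} and \emph{mixed} are meant as in \cite{WeilII}; in particular weights are integers. A complex $K$ on a variety $V$ has trace functions $t_{K,n}:V(k_n)\to\dbC$, and a complexity $\kappa(K)$ in the sense of \cite{SFFK}. An \emph{algebraic function} of complexity at most $c$ on $V$ is a sequence $f=(f_n)$ such that $f_n=t_{K,n}$ and $\overline{f_n}=t_{K',n}$ for all $n$, where $K,K'$ are mixed complexes with $\kappa(K),\kappa(K')\le c$. It is \emph{bounded} if $\sup_n\max\abs{f_n}<\infty$. We often omit the index $n$. If $\mcal V$ is lisse and pure of weight $w$, then $\overline{t_{\mcal V,n}}=q^{nw}t_{\mcal V^\vee,n}$, so $t_{\mcal V}$ is algebraic. Functions on open subsets are extended by zero.

The letter $C$ denotes constants which depend only on the complexity of the data. The symbols $O$ and $o$ refer to $n\to\infty$ with the data fixed, and need not be uniform.

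\section{Bounds on norms of algebraic operators}\label{section:operators}

Let $f$ be an algebraic function on $X\times Y$, and let $s_1\ge s_2\ge\cdots$ be the singular values of $T_n$. For $m\ge1$ put
\[M_m(n)=\Tr\big((T_nT_n^*)^m\big)=\sum_is_i^{2m}.\]
We prove Theorem~\ref{thm:norm} in the following more precise form.

\begin{propo}\label{propo:norm}
Assume that not all the $T_n$ vanish. For each $m\ge1$ there is an integer $w(m)$ with $\limsup_nM_m(n)^{1/n}=q^{w(m)}$. There is an integer $a$ such that
\begin{equation}\label{equation:sandwich}
ma\le w(m)\le ma+\dim X\qquad\text{for all }m\ge1,
\end{equation}
and Theorem~\ref{thm:norm} holds with this $a$.
\end{propo}

We will apply it through the following immediate consequence.

\begin{corol}\label{corol:gap}
Let $b\in\dbZ$. Suppose that either
\begin{enumerate}
\item $\norm{T_n}=o(q^{n(b+1)/2})$, or
\item $M_m(n)=O(q^{nv})$ for some $m\ge1$ and some $v<m(b+1)$.
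\end{enumerate}
Then $\norm{T_n}\le Cq^{nb/2}$ for all $n\ge1$.
\end{corol}

Indeed, either hypothesis forces $a<b+1$.

The proof of Proposition~\ref{propo:norm} has two ingredients. The first is the following theorem.

\begin{theo}[{\cite[Theorem~6.8 and \S\S6--7]{SFFK}}]\label{theo:sffk}
The complexity $\kappa$ is subadditive on direct sums and does not increase on passing to a direct summand. It is unchanged by shifts, Tate twists and extension of the ground field. For every $c$ there is a number $\beta$, independent of $k$, with the following property. If $V$ is a variety and $u$ a morphism, both of complexity at most $c$, then
\begin{gather*}
\kappa(K\otimes K')\le\beta\,\kappa(K)\kappa(K'),\qquad \kappa(u^*K),\ \kappa(Ru_!K),\ \kappa(\mathbb DK)\le\beta\,\kappa(K),\\
\sum_i\dim H^i_c(V_{\bar k},K)\le\beta\,\kappa(K).
\end{gather*}
Moreover, the constant sheaf on $V$, the Artin--Schreier sheaves on $\dbA^1$ and the Kummer sheaves on $\mathbb G_m$ have complexity at most $\beta$.
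\end{theo}

Mixed complexes are stable under $\otimes$, $u^*$ and $Ru_!$ \cite[3.3.1]{WeilII}. Hence algebraic functions are stable under sums, differences, products, complex conjugation, pull-back and summation along fibres, and these operations preserve bounded complexity.

\begin{lem}\label{lem:exponential}
For every $m\ge1$ there are distinct non-zero complex numbers $\alpha_j$ and non-zero integers $c_j$ such that
\[M_m(n)=\sum_jc_j\alpha_j^n\quad\text{for all }n\ge1,\qquad\text{and}\qquad\sum_j\abs{c_j}\le C^m.\]
\end{lem}

\begin{proof}
The kernel of $T_nT_n^*$ is the trace function of a complex $L$ on $X\times X$ of bounded complexity. Put $L_1=L$ and
\[L_{m+1}=Rp_{13!}\big(p_{12}^*L_m\otimes p_{23}^*L\big),\]
where the $p_{ij}:X^3\to X^2$ are the projections. By the trace formula, the trace function of $L_m$ is the kernel of $(T_nT_n^*)^m$. The varieties and morphisms in this recursion do not depend on $m$. Theorem~\ref{theo:sffk} therefore gives $\kappa(L_{m+1})\le\beta^4\kappa(L)\kappa(L_m)$, for a $\beta$ which depends only on the complexity of $X$.

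Let $\Delta:X\to X\times X$ be the diagonal. Then $M_m(n)$ is the alternating trace of the $n$-th power of Frobenius on $H_c^*(X_{\bar k},\Delta^*L_m)$. The total dimension of this space is at most $\beta^2\kappa(L_m)\le C^m$. Collecting equal eigenvalues proves the lemma.
\end{proof}

The second ingredient is a standard consequence of Deligne's theorem.

\begin{lem}\label{lem:orthogonality}
\begin{enumerate}
\item Let $V$ be smooth and connected of dimension $d$. Let $h=\sum_in_it_{\mcal V_i}$ be a non-empty sum, in which the $n_i$ are non-zero integers and the $\mcal V_i$ are pairwise non-isomorphic irreducible lisse sheaves, pure of weights $w_i$. Put $w=\max w_i$. Then $h_n=O(q^{nw/2})$ uniformly on $V(k_n)$, and
\[q^{-n(d+w)}\sum_{x\in V(k_n)}\abs{h_n(x)}^2=u(n)+O(q^{-n/2}),\]
where $u(n)$ is a bounded sequence with Ces\`aro mean $\sum_{w_i=w}n_i^2\ge1$. If $V$ is geometrically connected and $h$ is the trace function of a geometrically irreducible sheaf, then $u(n)=1$.
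\item Let $h$ be a non-zero algebraic function on any variety $V$. Then there is an integer $w$ such that
\[1\le\limsup_{n\to\infty}q^{-nw}\sum_{x\in V(k_n)}\abs{h_n(x)}^2<\infty.\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) The pointwise bound is clear. Expand the square. The terms with $w_i+w_j<2w$ contribute $O(q^{n(d+w-1/2)})$. If $w_i=w_j=w$, then $t_{\mcal V_i}\overline{t_{\mcal V_j}}$ is $q^{nw}$ times the trace function of $\mcal V_i\otimes\mcal V_j^\vee$, which is pure of weight $0$. By the trace formula and \cite[3.3.1]{WeilII}, the sum of this trace function over $V(k_n)$ is
\[q^{nd}\,\Tr\big(\mathrm{Frob}^n,\ H_c^{2d}(V_{\bar k},\mcal V_i\otimes\mcal V_j^\vee)(d)\big)+O(q^{n(d-1/2)}).\]
The space appearing here is dual to $\Hom_{V_{\bar k}}(\mcal V_i,\mcal V_j)$, and Frobenius acts on it with eigenvalues of modulus $1$. The action is semisimple, because in characteristic zero a tensor product of semisimple representations is semisimple. Hence the eigenvalue $1$ has multiplicity $\dim\Hom_V(\mcal V_i,\mcal V_j)=\delta_{ij}$, and this is the Ces\`aro mean of the trace. In the geometrically irreducible case the space is the line spanned by the identity.

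(2) Write $h=t_K$, and partition $V$ into smooth connected strata on which the cohomology sheaves of $K$ are lisse. Their irreducible constituents are pure \cite[3.4.1]{WeilII}. So on each stratum $h$ is either zero or of the form considered in (1). Take for $w$ the largest of the resulting exponents.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propo:norm}]
The number $M_m(n)$ is the squared Hilbert--Schmidt norm of the product $T_nT_n^*T_n\cdots$ of $m$ factors. The kernel of this product is a non-zero algebraic function. By Lemma~\ref{lem:orthogonality}(2) there is an integer $w(m)$ such that
\begin{equation}\label{equation:moment}
1\le\limsup_{n\to\infty}q^{-nw(m)}M_m(n)<\infty.
\end{equation}

Define $a$ by $q^a=\limsup_n\norm{T_n}^{2/n}$. The inequalities
\[\norm{T_n}^{2m}\le M_m(n)\le\abs{X(k_n)}\cdot\norm{T_n}^{2m}\]
show that $a$ is a real number and that \eqref{equation:sandwich} holds. By Cauchy--Schwarz, $M_m(n)^2\le M_{m-1}(n)M_{m+1}(n)$ for $m\ge2$, and hence $2w(m)\le w(m-1)+w(m+1)$. The differences $w(m+1)-w(m)$ thus form a non-decreasing sequence of integers. By \eqref{equation:sandwich} their averages tend to $a$. It follows that $a$ is an integer, and that $w(m+1)-w(m)=a$ for all $m$ at least some $m_0$.

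We now prove the upper bound. In the notation of Lemma~\ref{lem:exponential},
\[\sum_{n\ge1}M_m(n)t^n=\sum_j\frac{c_j\alpha_jt}{1-\alpha_jt}.\]
Comparing radii of convergence gives $\max_j\abs{\alpha_j}=q^{w(m)}$. Therefore, for \emph{every} $n\ge1$,
\[\norm{T_n}^{2m}\le M_m(n)\le C^mq^{nw(m)}\le C^mq^{nma}\cdot q^{n\dim X}.\]
Fix $n$, take $m$-th roots, and let $m\to\infty$. We obtain $\norm{T_n}^2\le Cq^{na}$.

Finally, let $\Lambda=\limsup_nq^{-na}\norm{T_n}^2$. For $j\ge1$ we have $M_{m_0+j}(n)\le\norm{T_n}^{2j}M_{m_0}(n)$ and $w(m_0+j)=w(m_0)+ja$. So \eqref{equation:moment} gives
\[1\le\Lambda^j\cdot\limsup_{n\to\infty}q^{-nw(m_0)}M_{m_0}(n).\]
The last factor is finite and independent of $j$, so $\Lambda\ge1$.
\end{proof}

\section{Bounds on averages of representations}\label{section:representations}

\subsection{Irreducible kernels}
Let $X$ and $Y$ be geometrically irreducible, and put $d=\dim X+\dim Y$. Let $\mcal W$ be a geometrically irreducible lisse sheaf, pure of weight $0$, on a smooth dense open subset $U\subseteq X\times Y$. We say that $\mcal W$ is of \emph{product type} if, over $\bar k$ and on some dense open subset, it is isomorphic to an external product $\mcal A\boxtimes\mcal B$ of lisse sheaves. Let $T_n$ be the operator with kernel $t=t_{\mcal W}$, and let $s_1\ge s_2\ge\cdots$ be its singular values.

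\begin{propo}\label{propo:kernel}
In all cases $s_2=o(q^{nd/2})$. If $\mcal W$ is not of product type, then
\[\norm{T_n}\le Cq^{n(d-1)/2}\qquad\text{for all }n\ge1.\]
\end{propo}

When $X$ and $Y$ are curves this is the optimal bound $C\sqrt{q^n}$. The usual application of Cauchy--Schwarz gives only $O(q^{3n/4})$.

\begin{proof}
By Lemma~\ref{lem:orthogonality}(1), $\sum_is_i^2=\sum\abs t^2=(1+o(1))q^{nd}$. We compute the fourth moment,
\[\sum_is_i^4=\sum_{x,x'}\Big|\sum_yt(x,y)\overline{t(x',y)}\Big|^2.\]
Put $e=\dim Y$. Let $p$ be the projection to $X\times X$ from the variety of triples $(x,x',y)$ with $(x,y),(x',y)\in U$. Let $\mcal N$ be the restriction of
\[R^{2e}p_!\big(\mcal W(x,y)\otimes\mcal W(x',y)^\vee\big)\]
to a smooth dense open subset of $X\times X$ on which it is lisse. Write $\mcal W_x$ for the restriction of $\mcal W$ to the fibre over $x$. The stalk of $\mcal N(e)$ at a geometric point $(x,x')$ is dual to $\Hom(\mcal W_x,\mcal W_{x'})$, and $\mcal N$ is pure of weight $2e$. The inner sum above is $O(q^{ne})$ everywhere. On the open subset it equals $t_{\mcal N}(x,x')+O(q^{n(e-1/2)})$, by \cite[3.3.1]{WeilII}. Hence
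\begin{equation}\label{equation:fourth}
\sum_is_i^4=\sum_{x,x'}\abs{t_{\mcal N}(x,x')}^2+o(q^{2nd}).
\end{equation}

Suppose that $\mcal W$ is of product type. Then $\mcal A$ and $\mcal B$ are irreducible, so $\mcal N$ is geometrically and generically isomorphic to $\mcal A\boxtimes\mcal A^\vee$, which is irreducible. By \eqref{equation:fourth} and Lemma~\ref{lem:orthogonality}(1), $\sum s_i^4=(1+o(1))q^{2nd}$. Therefore
\[s_1^2\ge\frac{\sum s_i^4}{\sum s_i^2}=(1-o(1))\sum_is_i^2,\]
and so $s_2=o(q^{nd/2})$.

It remains to show that $\mcal N=0$ if $\mcal W$ is not of product type. For then $s_1=o(q^{nd/2})$ by \eqref{equation:fourth}, and Corollary~\ref{corol:gap}(1) completes the proof.

Assume that $\mcal N\ne0$, and work over $\bar k$. There is a point $x'$ such that $\Hom(\mcal W_x,\mcal W_{x'})\ne0$ for all $x$ in a dense open set. The sheaf $\mcal W_{x'}$ has finitely many irreducible constituents. One of them, say $\mcal B$, is thus a quotient of $\mcal W_x$ for a dense set of $x$. Shrink $U$ so that $\mcal W\otimes\mcal B^\vee$ is lisse on it, and let $p_1:U\to X$ be the projection. Then $\mcal A'=R^{2e}p_{1!}(\mcal W\otimes\mcal B^\vee)(e)$ is lisse and non-zero on a dense open subset of $X$. Since $p_1$ is smooth of relative dimension $e$, adjunction gives a non-zero map $\mcal W\otimes\mcal B^\vee\to p_1^*\mcal A'$ over this subset. Equivalently, we have a non-zero map $\mcal W\to\mcal A'\boxtimes\mcal B$. The irreducible constituents of the target are the sheaves $\mcal A\boxtimes\mcal B$ with $\mcal A$ a constituent of $\mcal A'$. As $\mcal W$ is irreducible, it is of product type.
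\end{proof}

\subsection{Arbitrary subvarieties}
Let $G$ be a connected algebraic group. For a function $h$ on $G(k_n)$ and a unitary representation $\rho$, write $\rho(h)=\sum_gh(g)\rho(g)$. The operator with kernel $h(xy^{-1})$ is the image of $h$ in the regular representation. Its norm is therefore the maximum of $\norm{\rho(h)}$ over all irreducible $\rho$. We write $\norm h'$ for the maximum of $\norm{\rho(h)}$ over the irreducible $\rho$ of dimension greater than one, with $\norm h'=0$ if there are none.

\begin{lem}\label{lem:bounded}
If $h$ is a bounded algebraic function on $G$, then $\norm{h_n}'=o(q^{n\dim G})$.
\end{lem}

\begin{proof}
The values of $h$ on a proper closed subset contribute $O(q^{n(\dim G-1)})$. We may thus restrict to a dense open subset on which $h$ is zero or has the form in Lemma~\ref{lem:orthogonality}(1). Since $h$ is bounded, that lemma shows that all the weights $w_i$ are at most $0$. The terms of negative weight contribute $O(q^{n(\dim G-1/2)})$. So we may assume that $h=t_{\mcal V}$, with $\mcal V$ irreducible and pure of weight $0$.

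By Clifford theory, $\mcal V$ is induced from a geometrically irreducible sheaf defined over some extension $k_r$. Its trace function over $k_n$ vanishes if $r\nmid n$. If $r\mid n$, it is the sum of the trace functions of the $r$ conjugates of that sheaf. Replacing $k$ by $k_r$, we may therefore assume that $\mcal V$ is geometrically irreducible.

The map $(x,y)\mapsto xy^{-1}$ is isomorphic to a projection $G\times G\to G$, so the pull-back of $\mcal V$ along it is geometrically irreducible. An irreducible representation $\rho$ with $\dim\rho>1$ occurs at least twice in the regular representation. Hence $\norm{\rho(h_n)}$ is at most the second singular value of the kernel $h_n(xy^{-1})$. By Proposition~\ref{propo:kernel}, this is $o(q^{n\dim G})$.
\end{proof}

We will also use the standard estimate
\begin{equation}\label{equation:order}
\abs{G(k)}\ge(\sqrt q-1)^{2\dim G}\ge(q/12)^{\dim G}.
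\end{equation}
By Lang's theorem it reduces to the cases of unipotent groups, reductive groups and abelian varieties.

\begin{proof}[Proof of Theorem~\ref{thm:weil}]
Put $e=\dim Z$ and $S_n(g)=\sum_{\gamma(z)=g}\varphi_n(z)$. We must show that $\norm{S_1}'\le Cq^{e-1/2}$. We first prove that
\begin{equation}\label{equation:qualitative}
\norm{S_n}'=o(q^{ne}).
\end{equation}
Consider the morphisms
\[\pi_m:Z^{2m}\to G,\qquad(z_1,\dots,z_{2m})\mapsto\gamma(z_1)^{-1}\gamma(z_2)\cdots\gamma(z_{2m-1})^{-1}\gamma(z_{2m}).\]
The closures of their images form an increasing chain of geometrically irreducible subsets. The chain stabilizes at a closed subgroup, one coset of which contains $\gamma(Z)$. By hypothesis this subgroup is $G$, so we may fix $m$ such that $\pi_m$ is dominant.

Let $R$ be the algebraic function on $G$ obtained by summing $\prod_i\overline{\varphi(z_{2i-1})}\varphi(z_{2i})$ along the fibres of $\pi_m$. Then
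\[\rho(R_n)=\big(\rho(S_n)^*\rho(S_n)\big)^m.\]
Choose a dense open subset $U\subseteq G$ over which the fibres of $\pi_m$ have dimension $2me-\dim G$. The set $\pi_m^{-1}(G\smallsetminus U)$ is a proper closed subset of the geometrically irreducible variety $Z^{2m}$. Since $\varphi$ is bounded, the values of $R_n$ outside $U$ contribute $O(q^{n(2me-1)})$ to $\norm{R_n}'$. On $U$, the function $q^{-n(2me-\dim G)}R_n$ is algebraic and bounded. Lemma~\ref{lem:bounded} now gives $\norm{R_n}'=o(q^{2nme})$, which is \eqref{equation:qualitative}.

In order to apply Theorem~\ref{thm:norm}, we remove the one-dimensional representations by an algebraic operation. Define
\[F_n(g)=\sum_{z\in Z(k_n)}\ \sum_{x,y\in G(k_n)}\varphi_n(z)\big(\mathbf 1_{\gamma(z)=g}-\mathbf 1_{\gamma(z)[x,y]=g}\big).\]
This is an algebraic function on $G$, with complexity bounded in terms of that of $G,Z,\gamma$ and $\varphi$. If $\rho$ is irreducible, Schur's orthogonality relations show that $\sum_{x,y}\rho([x,y])$ is the scalar $\abs{G(k_n)}^2(\dim\rho)^{-2}$. Hence
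\[\rho(F_n)=\abs{G(k_n)}^2\big(1-(\dim\rho)^{-2}\big)\rho(S_n).\]
The operator $T_n$ with kernel $F_n(xy^{-1})$ therefore satisfies
\[\tfrac34\abs{G(k_n)}^2\norm{S_n}'\le\norm{T_n}\le\abs{G(k_n)}^2\norm{S_n}'.\]
By \eqref{equation:qualitative}, $\norm{T_n}=o(q^{n(e+2\dim G)})$. Corollary~\ref{corol:gap}(1) then gives $\norm{T_1}\le Cq^{e+2\dim G-1/2}$, and the theorem follows from \eqref{equation:order}.
\end{proof}

\subsection{Homogeneous spaces}

\begin{proof}[Proof of Theorem~\ref{thm:angle}]
The subgroup $G_0$ generated by $H_1$ and $H_2$ is closed, connected and defined over $k$. It is the closure of the image of the multiplication map $(H_1\times H_2)^{\dim G}\to G$, and so has bounded complexity. Restricting $\rho$ to $G_0(k)$ and decomposing, we may assume that $G=G_0$ and that $\rho$ is irreducible. If $\dim\rho=1$, then $e_1e_2=e_{12}$.

Suppose that $\dim\rho>1$. Take $Z=H_1\times H_2$, $\varphi=1$ and $\gamma(h_1,h_2)=h_1h_2$. The image of $\gamma$ contains $1$ and generates $G$, so Theorem~\ref{thm:weil} applies. The sum in that theorem equals $\abs{H_1(k)}\abs{H_2(k)}\,e_1e_2$. By \eqref{equation:order}, applied to $H_1$ and $H_2$, we get $\norm{e_1e_2}\le Cq^{-1/2}$. Finally, $e_1e_2-e_{12}=e_1e_2(1-e_{12})$ has norm at most $\norm{e_1e_2}$.
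\end{proof}

\subsection{Generic subvarieties}

\begin{proof}[Proof of Theorem~\ref{thm:deligne}]
We treat the two parts together. In case (1), put $r=0$, $\mcal Q=\mcal P$ and $\xi_P(z)=\psi_n(P(z))$. In case (2), put $\mcal Q=\mcal P^r$ and $\xi_P(z)=\mathbf 1_{P(z)=0}-q^{-nr}$. In both cases $\xi$ is an algebraic function on $\mcal Q\times Z$, and its restriction to each $\{P\}\times Z$ has bounded complexity. For $P\in\mcal Q(k_n)$, let $T_P$ be the image of $\sum_z\xi_P(z)\gamma(z)$ in the regular representation of $G(k_n)$. It suffices to bound $\norm{T_P}$. Put
\[m=\dim G+1,\qquad v=\dim G+m(e-r),\qquad\mu_n(P)=\Tr\big((T_PT_P^*)^m\big).\]
Then $\mu$ is a non-negative algebraic function on $\mcal Q$.

We first bound the mean of $\mu_n$. Choose $P$ uniformly at random in $\mcal Q(k_n)$. Since $D+1\ge2m$, interpolation shows that the values of $P$ at any $2m$ or fewer distinct points are independent and uniformly distributed. Each $\xi_P(z)$ has mean zero, and $\mathbb E\abs{\xi_P(z)}^j\le q^{-nr}$ for all $j\ge2$. Expanding the trace gives
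\[\mathbb E\,\mu_n(P)\le\abs{G(k_n)}\sum_{z_1,\dots,z_{2m}\in Z(k_n)}\Big|\mathbb E\prod_{i=1}^m\xi_P(z_{2i-1})\overline{\xi_P(z_{2i})}\Big|.\]
A term vanishes if some point occurs exactly once among the $z_i$. In the remaining terms there are $j\le m$ distinct points. For each $j$ there are $O(q^{nej})$ such terms, each of size at most $q^{-nrj}$. As $e\ge r$, we conclude that
\begin{equation}\label{equation:mean}
\mathbb E\,\mu_n(P)=O(q^{nv}).
\end{equation}

Choose a dense open subset $\mcal U\subseteq\mcal Q$ on which $\mu$ is zero or has the form in Lemma~\ref{lem:orthogonality}(1). In the first case there is nothing to prove. In the second case let $w$ be the largest weight, so that $\mu_n=O(q^{nw/2})$ on $\mcal U$. Since $\mu_n\ge0$, \eqref{equation:mean} gives
\[\sum_{P\in\mcal U(k_n)}\mu_n(P)^2=O\big(q^{n(w/2+\dim\mcal Q+v)}\big).\]
By Lemma~\ref{lem:orthogonality}(1), $\dim\mcal Q+w\le w/2+\dim\mcal Q+v$. That is, $w/2\le v$. Hence $\mu_n=O(q^{nv})$ uniformly on $\mcal U(k_n)$.

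Now fix $n_0$ and $P\in\mcal U(k_{n_0})$, and regard $k_{n_0}$ as the ground field. Over the extension $k_{n_0n}$, the $m$-th moment of $T_P$ is $\mu_{n_0n}(P)=O(q^{n_0nv})$. Moreover $v<m(e-r+1)$, because $m>\dim G$. Corollary~\ref{corol:gap}(2), with $b=e-r$, gives $\norm{T_P}\le Cq^{n_0(e-r)/2}$.
\end{proof}

\appendix
\section{The algebraic regularity lemma}\label{appendix:regularity}

Tao's lemma \cite{Tao} partitions a definable bipartite graph over $\dbF_q$ into boundedly many pieces, each of relative discrepancy $O(q^{-1/4})$. Definable sets are images of rational points under quasi-finite morphisms \cite{CDM}, and we state our version in these terms. We treat only the discrepancy, and do not discuss the definability of the parts. Paley graphs show that the exponent below is optimal.

\begin{propo}\label{propo:regularity}
Let $X$ and $Y$ be geometrically irreducible, and put $d=\dim X+\dim Y$. Let $\pi:V\to X\times Y$ be a quasi-finite morphism, and put $E=\pi(V(k))$. There are partitions $X(k)=\bigsqcup X_i$ and $Y(k)=\bigsqcup Y_j$ into at most $C$ parts, and real numbers $\delta_{ij}$, such that
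\[\Big|\abs{E\cap(A\times B)}-\delta_{ij}\abs A\abs B\Big|\le Cq^{(d-1)/2}\sqrt{\abs A\abs B}\]
for all $A\subseteq X_i$ and $B\subseteq Y_j$. The constant $C$ depends only on the complexity of $X,Y$ and $\pi$.
\end{propo}

\begin{proof}
Call a function on $X(k)\times Y(k)$ \emph{small} if the associated operator has norm at most $Cq^{(d-1)/2}$. By the Hilbert--Schmidt bound, a function which is bounded by $C$ and supported on a proper closed subset of bounded complexity is small. We will show that $\mathbf 1_E$ differs by a small function from a sum of at most $C$ products $u(x)v(y)$, in which $u$ and $v$ take at most $C$ values. The proposition follows on partitioning according to these values and taking real parts.

There is a smooth dense open subset $U\subseteq X\times Y$, of bounded complexity, over which $\pi$ is a finite \'etale cover up to a universal homeomorphism. Its monodromy group $\Gamma$ is a permutation group of bounded degree. A point of $U(k)$ lies in $E$ if and only if its Frobenius class in $\Gamma$ has a fixed point. Thus, on $U(k)$,
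\[\mathbf 1_E=\sum_\tau c_\tau t_\tau,\qquad\abs{c_\tau}\le1,\]
where $\tau$ runs over the irreducible representations of $\Gamma$, viewed as lisse sheaves of weight $0$. Each $\tau$ is a direct summand of a bounded tensor power of the permutation representation, so it has bounded complexity by Theorem~\ref{theo:sffk}.

If $\tau$ is geometrically reducible, it is induced from a proper extension of $k$, and $t_\tau$ vanishes on $U(k)$. If $\tau$ is geometrically irreducible and not of product type, then $t_\tau$ is small by Proposition~\ref{propo:kernel}.

Suppose that $\tau$ is geometrically irreducible and of product type, and write $t=t_\tau$. Consider the sheaves $\tau(x,y)\otimes\tau(x',y')$ and $\tau(x,y')\otimes\tau(x',y)$, on the open set where all four points lie in $U$. They are geometrically irreducible and geometrically isomorphic. Hence, for some constant $\alpha$,
\[t_n(x,y)t_n(x',y')=\alpha^nt_n(x,y')t_n(x',y)\qquad\text{for all }n.\]
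By Lemma~\ref{lem:orthogonality}(1), $t_n$ is not identically zero for large $n$. Taking $(x,y)=(x',y')$ shows that $\alpha=1$.

If $t$ vanishes on $U(k)$, there is nothing to do. Otherwise choose $(x_0,y_0)\in U(k)$ with $t(x_0,y_0)\ne0$, and put
\[u(x)=t(x,y_0),\qquad v(y)=t(x_0,y)/t(x_0,y_0).\]
The values of $u$ and $v$ lie in a finite set which depends only on the degree of $\Gamma$. The difference $t(x,y)-u(x)v(y)$ vanishes unless one of $(x,y)$, $(x,y_0)$, $(x_0,y)$ lies outside $U$. This condition defines a proper closed subset of bounded complexity, so the difference is small.
\end{proof}

\end{document}
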